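\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\calclayout
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\newtheorem*{cord}{Corollary D}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bF}{\mathbb F}
\newcommand{\BB}{\mathbf B}
\newcommand{\CC}{\mathbf C}
\newcommand{\DD}{\mathbf D}
\newcommand{\PP}{\mathbf P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\la}{\langle}
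\newcommand{\ra}{\rangle}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\sch}{\chi_{1/2}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Qd}{Qd}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}

\begin{document}

\title[Smooth actions on spheres]{Smooth actions on spheres with rank one\\ prime power isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite groups $G$ that act smoothly on a homotopy sphere with rank one prime power isotropy, except when $G/O(G)\cong PSL_2(17)$. Besides being $\Qd(p)$-free of rank at most two, $G$ must satisfy an explicit condition on its involutions. As a consequence, every rank two group of odd order acts freely and smoothly on a product of two spheres.
\end{abstract}

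\maketitle

\section{Introduction}

The \emph{rank} of a finite group is the largest $r$ such that it contains $(\bZ/p)^r$ for some prime $p$. By Swan \cite{swan}, every group of rank one acts freely on a finite complex with the homotopy type of a sphere. For smooth actions Milnor \cite{milnor} found a second condition, that all involutions be central, and Madsen, Thomas and Wall \cite{mtw} proved that the two conditions suffice. This paper treats the next case, in which every isotropy group is a cyclic $p$-group or a generalized quaternion $2$-group.

\begin{question}
Which finite groups act smoothly on a homotopy sphere with rank one prime power isotropy?
\end{question}

A homotopy sphere is a closed smooth manifold homotopy equivalent to a sphere, and actions on it are assumed to be effective.

Hambleton and Yal\c{c}\i n \cite[Theorem A]{hy} solved the corresponding problem for finite $G$-CW-complexes. Such a complex exists if and only if $G$ has rank at most two and is \emph{$\Qd(p)$-free}. This means that for odd $p$ the group $\Qd(p)=(\bZ/p)^2\rtimes SL_2(p)$ embeds in no $N_G(K)/K$ with $p\nmid |K|$. Reeh and Yal\c{c}\i n \cite{ry} then realized all monotone Borel--Smith functions, up to multiples, by complexes with prime power isotropy. For some groups one can also make the fixed sets homotopy spheres \cite{hpy,hy2}. The recent survey \cite{survey} presents these complexes as potential models for smooth actions. Our main result says that smooth actions require one more condition. As usual, $O(G)$ is the largest normal subgroup of odd order.

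\begin{thma}
If a finite group $G$ acts smoothly on a homotopy sphere with rank one prime power isotropy, then $G$ has rank at most two, is $\Qd(p)$-free, and has a weight function. The converse holds whenever $G/O(G)\not\cong PSL_2(17)$.
\end{thma}

Weight functions are defined as follows. For an involution $t\in G$, let $K_t^+$ be the subgroup generated by all involutions of $C_G(t)$. Let $K_t$ be the subgroup generated by $t$ and all products $ss'$ of involutions $s,s'\in C_G(t)\smallsetminus\{t\}$. We call $t$ \emph{tame} if $K_t$ is a $2$-group of rank one. We call $t$ \emph{rigid} if it inverts either an element of order $pq$, or the centre of a non-abelian subgroup of order $p^3$ and exponent $p$, where $p\neq q$ are odd primes.

\begin{definition}
A \emph{weight function} is a conjugation invariant function $\delta$ from the involutions of $G$ to $\bQ\cap[0,\frac12]$ such that
\begin{enumerate}
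\item[(W1)] its values on the involutions of any four-subgroup add up to $1$;
\item[(W2)] $\delta(t)=0$ unless $t$ is tame;
\item[(W3)] $\delta(t)=\frac12$ if $t$ is rigid.
\end{enumerate}
If $G$ has no four-subgroup, we always take $\delta\equiv\frac12$.
\end{definition}

The existence part of Theorem A is deduced from a realization theorem.

\begin{thmb}
Let $G$ be $\Qd(p)$-free of rank at most two, and let $\delta$ be a weight function such that
\begin{enumerate}
\item[\textup{(W4)}] if $0<\delta(t)<\frac12$, then no element of order $4$ in $K_t^+$ normalizes a subgroup of odd prime order that is inverted by $t$.
\end{enumerate}
Then $G$ acts smoothly on a homotopy sphere $\Sigma$ with rank one prime power isotropy, and $\dim\Sigma^t+1=\delta(t)(\dim\Sigma+1)$ for every involution $t$.
\end{thmb}

\begin{corc}
The simple groups $A_5$, $A_6$, $PSL_2(7)$, $PSU_3(3)$ and $PSU_3(4)$ act smoothly on homotopy spheres with rank one prime power isotropy. No other non-abelian simple group does, with the possible exception of $PSL_2(17)$.
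\end{corc}

The group $A_6$ has no such linear action. For homotopy representations the corresponding list is infinite \cite[Theorem C]{hy2}.

\begin{cord}
Every group covered by Theorem B acts freely and smoothly on a product of two standard spheres. This includes all rank two groups of odd order, and all $\Qd(p)$-free rank two groups that have no four-subgroup or have a central involution.
\end{cord}

For $p$-groups this is due to Adem--Davis--\"Unl\"u \cite{adu} and \"Unl\"u--Yal\c{c}\i n \cite{uy}. For finite complexes it is due to Adem--Smith \cite{as} and Jackson \cite{jackson}.

\begin{example}
The group $S_5$ has no weight function, since (W1) forces $\delta\equiv\frac13$ and a transposition is not tame. So the $S_5$-complex of \cite{hpy} has no smooth counterpart with the same isotropy.

Allowing composite isotropy does not rescue the smooth version of \cite[Theorem A]{hy}. Let $P$ be non-abelian of order $p^3$ and exponent $p\geq5$. Form $G=P\rtimes S_4$, where odd permutations act by an automorphism of order two inverting $Z(P)$. Then $G$ is $\Qd(p)$-free of rank two. In a smooth action on a homotopy $(n-1)$-sphere with rank one isotropy, $Z(P)$ would act freely by Smith theory. A transposition would fix a set of dimension $n/3-1$ by Borel's formula. This contradicts Corollary \ref{cor:half}.
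\end{example}

We do not settle the case $G/O(G)\cong PSL_2(17)$, where (W4) fails because of the subgroup $\bZ/17\rtimes\bZ/8$. We also do not classify the groups that act with rank one isotropy of composite order.

Section \ref{s:dih} proves the necessary conditions. In Section \ref{s:rep} a weight function is turned into Sylow representations, and in Section \ref{s:normal} into a normal map. Section \ref{s:local} reduces surgery at the primes dividing $2|G|$ to semicharacteristic invariants, and Section \ref{s:vanish} makes these vanish. This gives a manifold $M$ that is a homology sphere at these primes. In Section \ref{s:int} we form a smooth substitute for the join $M*M$ from two identical halves. The remaining torsion then occurs twice and can be removed. Section \ref{s:main} completes the proofs.

\section{Dihedral groups and the necessary conditions}\label{s:dih}

The goal of this section is the following result.

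\begin{theorem}\label{thm:nec}
If $G$ acts smoothly on a homotopy sphere with rank one prime power isotropy, then $G$ has a weight function.
\end{theorem}

Manifolds are smooth and compact. Bundles are \emph{stably} isomorphic if they become isomorphic after adding trivial bundles with trivial action. An element $\eps=\eps_+-\eps_-$ of the Burnside ring $A(H)$ acts on $H$-manifolds by $\eps\times A=(\eps_+\times A)\sqcup-(\eps_-\times A)$.

Let $H=C\rtimes Q$, with $C$ cyclic of odd order and $Q$ a $2$-group. By Dress \cite{dress} there is an idempotent $e_C\in A(H)_{(2)}$ with mark $1$ at the subgroups containing $C$ and mark $0$ at the others. We fix $\eps_C\in A(H)$ which is an odd multiple of $|C|e_C$.

\begin{lemma}\label{lem:nil}
Suppose $\eps\in A(H)$ restricts to zero on each isotropy group of a closed $H$-manifold $A$. Then some $\eps^j\times A$ bounds an $H$-manifold that maps to $A$, with tangent bundle stably pulled back from $TA$.
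\end{lemma}

\begin{proof}
Bordism of such manifolds is a homology theory on $H$-spaces over $A$, with an action of $A(H)$. On an orbit $H/K$ the action factors through $A(K)$. Now use induction on the cells of $A$.
\end{proof}

Let $g\neq1$ have odd order and let $t$ be an involution inverting $g$. For a closed $\la g,t\ra$-manifold $A$ of dimension $2k+1$, define elements of $\bF_2$ by
$$s_g(A)=\sum_{i\leq k}\tr\bigl(g\mid H_i(A;\bF_2)\bigr),\qquad \sch(A)=\sum_{i\leq k}\dim H_i(A;\bF_2).$$
If the components have different odd dimensions, $\sch$ is summed over them. For free actions the next result goes back to Lee \cite{lee} and to Montgomery and Yang (see \cite{nakaoka}).

\begin{proposition}\label{pro:lee}
Suppose that $\dim A^t<k$.
\begin{enumerate}[\upshape(i)]
\item If $A=\bd T$ with $\dim T^t\leq k$, then $s_g(A)\equiv\chi(T^g)$ and $\sch(A)\equiv\chi(T)$. The second formula needs only the action of $t$.
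\item If $t$ acts freely on $A^g$, then $s_g(A)=\sch(A^g)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $I$ be the image of $H_{k+1}(T;\bF_2)\to H_{k+1}(T,A;\bF_2)$. The exact sequence of the pair and duality give $s_g(A)\equiv\chi(T^g)+\tr(g\mid I)$ and $\sch(A)\equiv\chi(T)+\dim I$. A generic $(k+1)$-cycle $x$ misses $T^t$, so the points of $x\cap tx$ come in pairs. Thus the non-singular form $x\cdot tx'$ on $I$ is alternating. Hence $\dim I$ is even, and $t=u+u^*$ for some endomorphism $u$ of $I$. The involution $t'=tg$ is self-adjoint, so $\tr(g)=\tr(ut')+\tr(u^*t')=0$.

(ii) If $A^g=\emptyset$, apply (i) and Lemma \ref{lem:nil} with $\eps=\eps_{\la g\ra}$, noting that $s_g(\eps\times A)=s_g(A)$. It follows that, in general, both sides depend only on the unoriented bordism class of $A^g$ with its free involution and normal bundle.

This bundle is a sum of complex bundles on which $t$ acts antilinearly. So the classifying space is the Borel construction of a product of spaces $BU(m)$ under conjugation. Its mod $2$ homology is spanned by the manifolds $S^a\times_{\la t\ra}\prod\mathbb CP^{j_i}$. We may therefore assume that $A^g=S^a\times F$, with $t$ antipodal on $S^a$ and normal bundle $\nu$ pulled back from $F$. These are the fixed data of $S^a\times\bR P(\nu\oplus\bR)$. For that manifold both sides equal $\chi(F)$, by the K\"unneth formula and duality.
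\end{proof}

\begin{corollary}\label{cor:half}
If $\la g,t\ra$ acts on a closed manifold $A$ with the mod $2$ homology of a sphere, and $A^g=\emptyset$, then $\dim A^t+1\geq\frac12(\dim A+1)$.
\end{corollary}

\begin{proof}
The dimension of $A$ is odd by the Lefschetz theorem, and $s_g(A)=1$.
\end{proof}

We will often use the following fact. In a rank two $2$-group $S$ with a central involution $z$, a non-central involution $s$ is conjugate to $sz$. Indeed, all involutions of $C_S(s)$ lie in $\la s,z\ra$, and $C_S(s)$ is smaller than its normalizer.

\begin{proof}[Proof of Theorem \ref{thm:nec}]
We may assume that $G$ has a four-subgroup. Let $\Sigma$ be the sphere, and put $\delta_0(t)=(\dim\Sigma^t+1)/(\dim\Sigma+1)<1$. Borel's formula gives (W1).

Suppose that $\Sigma^t\neq\emptyset$. It is a mod $2$ homology sphere, and the kernel $K$ of the $C_G(t)$-action on it is a rank one $2$-group. Involutions $s,s'\neq t$ and odd order subgroups of $C_G(t)$ act freely on it. By Corollary \ref{cor:half}, $\la s,s'\ra$ is a $2$-group. By Dotzel--Hamrick \cite{dh}, its dimension function on $\Sigma^t$ is that of a real representation, in which $s$ and $s'$ must act as $-1$. So $ss'\in K$, and $t$ is tame.

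An element of order $pq$ has no fixed points. Neither does the centre of a non-abelian group of order $p^3$ and exponent $p$, since $(\bZ/p)^2$ would act freely on its fixed set. Hence $\delta_0(t)\geq\frac12$ for rigid $t$, and we are done if $\delta_0\leq\frac12$.

If $\delta_0(a)>\frac12$, then $a$ is central in every Sylow subgroup containing it, by the fact above and (W1). So each four-subgroup contains exactly one conjugate of $a$, and the other involutions are not rigid. Put $\delta=\frac12$ on the class of $a$, and $\delta=\delta_0/(2-2\delta_0(a))$ elsewhere.
\end{proof}

\section{Sylow representations}\label{s:rep}

Until Section \ref{s:main}, $G$ and $\delta$ are as in Theorem B, and $G_p$ is a Sylow $p$-subgroup. We use \emph{$G$-invariant families} $V=\{V_p\}$ in the sense of \cite{hy}: complex representations of the $G_p$, of equal dimension, whose characters agree on $G$-conjugate elements. Such a family gives a representation of each subgroup $P$ of prime power order. Write $n(P)=\dim_\bR V^P$, $n=n(1)$ and $\Gamma_P=N_G(P)/P$.

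We call $P$ \emph{closed} if $n(P)>0$ and $K_t\leq P$ for every involution $t\in P$. An element $g\neq1$ of odd order, or the group $\la g\ra$, is \emph{critical} if it is inverted by an involution $t$ with $\delta(t)<\frac12$.

\begin{proposition}\label{pro:V}
There is a $G$-invariant family $V$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item $n(P)=0$ if $P$ has rank two, $n(\la t\ra)=\delta(t)n$ for involutions $t$, and $n(P)\leq n/3$ if $P\neq1$ has odd order.
\item If $P<P'$ and $n(P)>0$, then $n(P')\leq n(P)/2$, unless $P'\leq PK_t$ for an involution $t\in P$. In that case $n(P')=n(P)$.
\item Let $P$ be a closed $2$-group, and let a $2$-element $y\in\Gamma_P$ invert a non-trivial element of odd order. Then the character of $V^P$ vanishes at $y$, unless $P=1$ and $y^2=1$.
\item A critical subgroup $C$ has prime power order and odd order centralizer, and $n(C)>0$. Some non-trivial real irreducible representation of $C$ occurs in $V$ at least $n(C)$ times.
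\end{enumerate}
\end{proposition}

For tame $t$, let $u_t$ be the function on $C_G(t)$ that equals $1$ on $K_t$, $-1$ on $K_t^+\smallsetminus K_t$, and $0$ elsewhere. It is a positive multiple of a character induced from $K_t^+$. Define a class function $\psi$ on the $2$-elements of $G$ by
$$\psi(1)=1,\qquad\psi(t)=2\delta(t)-1,\qquad\psi(x)=\delta(t)u_t(x),$$
where in the last formula $x$ has order at least $4$ and $t$ is the involution in $\la x\ra$. The product $\delta(t)u_t$ is zero if $\delta(t)=0$. For every involution $t$ and every $2$-element $x\in C_G(t)$,
\begin{equation}\label{eq:even}
\tfrac12\bigl(\psi(x)+\psi(tx)\bigr)=\delta(t)u_t(x).
\end{equation}
For an involution $x\neq t$ this is (W1). If $x$ has order at least $4$ and $\la x\ra$ contains an involution $s\neq t$, both sides vanish, because $t\in K_s^+\smallsetminus K_s$ when $s$ is tame and $x^2\notin K_t$ when $t$ is tame. The other cases are immediate.

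\begin{lemma}\label{lem:char}
Let $z$ be a central involution of $G_2$.
\begin{enumerate}[\upshape(i)]
\item If $s$ is tame and $K_s^+$ has an element of order $4$, then $Z(G_2)$ is cyclic and $s$ is conjugate to $z$.
\item A positive multiple of $\psi$ is a character of $G_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Otherwise a Sylow subgroup of $C_G(s)$ has a central four-subgroup. This contains all its involutions, so it equals $K_s^+$.

(ii) If $G_2$ has rank one, $\psi$ is a multiple of the regular character. Otherwise it suffices to treat $\psi'=\psi-\delta(z)u_z$. If $Z(G_2)$ contains a four-group $\la z,s\ra$, then $\psi'=\delta(s)u_s+\delta(sz)u_{sz}$.

Let $Z(G_2)$ be cyclic. Then $\delta(s)=(1-\delta(z))/2$ for all involutions $s\neq z$ of $G_2$. So $\psi'(1)=-\psi'(z)=1-\delta(z)$. The only other non-zero values are $\psi'(x)=\delta(s)u_s(x)$, where $x$ has order at least $4$ and $\la x\ra$ contains an involution $s\neq z$. If there is no such value, $\psi'$ is a multiple of $\Ind_{\la z\ra}^{G_2}(\mathrm{sgn})$.

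If there is one, $s$ is conjugate to $z$ by (i). Then $\delta\equiv\frac13$, and $K_z$ contains a cyclic subgroup $\la c\ra$ of order $4$ that is normal in $G_2$. Being a square, $s$ centralizes $c$. The involutions of $G_2$ that centralize $c$ lie in $C_{K_z}(c)\la s\ra$. Here $C_{K_z}(c)$ is cyclic, and $s$ acts on it as a power congruent to $1$ mod $4$. So these involutions are just $z$, $s$ and $sz$. Hence no other involution is a square, $C_{G_2}(s)$ has index two, and $\psi'=\frac13\Ind_{C_{G_2}(s)}^{G_2}u_s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:V}]
Let $V_2$ afford a multiple of $\psi$, and let $P$ be a $2$-group with a central involution $t$. By \eqref{eq:even}, $n(P)=\delta(t)n/[PK_t:K_t]$ if $\delta(t)>0$ and $P\cap K_t^+\leq K_t$, and $n(P)=0$ otherwise. This gives (i) and (ii) at the prime $2$.

If $P\neq1$ is closed, the character of $V^P$ is supported on $PK_t^+/P$, which is central in $\Gamma_P$. If $P=1$ and $y$ has order at least $4$, the involution $t\in\la y\ra$ centralizes the inverted element. So $y$ lies in no normal $2$-subgroup of $C_G(t)$. This proves (iii).

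Let $p$ be odd. If $G_p$ is cyclic, take the regular representation. If its elements of order $p$ generate $E\cong(\bZ/p)^2$, induce the reduced regular representation of $E$. In the remaining case, a normal $(\bZ/p)^2$ and an element of order $p$ outside it generate a non-abelian group of order $p^3$ and exponent $p$. Its centre is $Z=\Omega_1Z(G_p)$, and we induce the reduced regular representation of $Z$.

This last choice respects fusion. Indeed, Jackson \cite[Theorem 47]{jackson} provides a representation of $G_p$ that respects fusion and in which rank two subgroups fix no non-zero vector. In it $Z$ fixes no non-zero vector. Any other subgroup $Z'$ of order $p$ does, because the complements to $Z$ in $ZZ'$ are conjugate. So $Z$ is not $G$-conjugate to $Z'$.

After passing to multiples of a common dimension, (i) and (ii) follow by inspection. Finally, let $t$ invert $C$, with $\delta(t)<\frac12$. If $|C_G(C)|$ were even, $t$ would centralize an involution $z\in C_G(C)$. Then $z$ is not tame, so $\delta(t)=\delta(tz)=\frac12$, a contradiction. Since $t$ is not rigid, $C$ is a $p$-group, and in the third case it contains no conjugate of $Z$. The rest of (iv) is read off from $V_p$.
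\end{proof}

\section{Equivariant normal maps}\label{s:normal}

By \cite[Theorem 2.1]{hy}, there is a finite-dimensional contractible $G$-CW-complex $B_0$ with prime power isotropy such that $B_0^P$ is $\bZ_{(p)}$-acyclic for each $p$-subgroup $P$. Replacing $B_0$ by $B_0*B_0$ makes these fixed sets simply connected. By L\"uck--Oliver \cite[Theorem 2.7]{lo}, some multiple of any compatible family of isotropy representations over a finite-dimensional complex is the family of fibres of a complex $G$-bundle.

Let $\xi_0$ be such a bundle over $B_0$. We take its fibres $V_0$ to be a multiple, divisible by $8|G|$, of the family in Proposition \ref{pro:V}. From now on $V=V_0^{\oplus l}$ and $\xi=\xi_0^{\oplus l}$, where $l$ will be chosen in Section \ref{s:vanish}.

We enlarge $B_0$ and the sphere bundle $S(\xi)$, so that fixed sets of odd order subgroups can have $2$-adically non-trivial normal bundles. Let $\BB$ classify stable oriented $G$-bundles. Let $Z_0$ be $B_0$ or $S(\xi)$, mapped to $\BB$ by $\xi$. For a $p$-group $P\neq1$ with $p$ odd and $Z_0^P\neq\emptyset$, form the homotopy pullbacks
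$$\wh Z^P=\BB^P\times_\BB Z_0,\qquad Z^P=(Z_0^P)_{(p)}\times_{(\wh Z^P)_{(p)}}\wh Z^P.$$
Here $\BB^P$ stands for the component $BSO\times\prod BU(m_i)$ determined by $V$. Thus $\wh Z^P$ fibres over $Z_0$ with fibre $\prod BU(m_i)$, and is simply connected. For all other subgroups put $Z^P=Z_0^P$. By Elmendorf \cite{elm} this diagram is the fixed point diagram of a $G$-space $Z$, with maps $Z_0\to Z\to\BB$. We write $B$ and $X$ for the spaces obtained from $B_0$ and $S(\xi)$, and again $\xi$ for their stable bundles. There is a map $X\to B$ over $\BB$. The construction has two properties:
\begin{itemize}
\item For each $p$-group $P$, the map $Z_0^P\to Z^P$ is a $p$-local equivalence of nilpotent (or empty) spaces, and $\pi_1(Z^P)$ is an abelian torsion group without $p$-torsion.
\item For $P\neq1$ of odd order, $Z^P\to\wh Z^P$ is a mod $2$ homology equivalence.
\end{itemize}

A \emph{normal map} over $Z$ is an equivariant map $f\colon A\to Z$ from a manifold, with a stable equivariant isomorphism $TA\cong f^*\xi$. Over $X\times B$ and $B\times B$ we use $\xi\times\xi$. Bordisms carry the same structure. A normal map over $X$ or $X\times B$ has rank one prime power isotropy. Its isotropy groups are closed unless some $A^t$ has \emph{bad} components, meaning components not fixed pointwise by $K_t$.

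\begin{lemma}\label{lem:bad}
Let $A$ be a normal map over $Z=X$ or $X\times B$. Suppose that the bad components of each $A^t$ lie in the interior and bound a $C_G(t)$-normal map over $Z^t$. Then $A$ is bordant, relative to its boundary, to a normal map with closed isotropy.
\end{lemma}

\begin{proof}
Attach to $A\times I$ the $G$-orbit of the disc bundle of $\xi/\xi^t$ over the null-bordism. The action on the sphere bundle is free, since $t$ acts as $-1$ and the isotropy groups have rank one.
\end{proof}

Our starting manifold is built with the Burnside ring, in the manner of Petrie \cite{petrie}.

\begin{proposition}\label{pro:start}
There is a closed normal map $M_1$ over $X$ of dimension $n-1$, with closed isotropy. It has degree one, and degree prime to $p$ on the fixed set of each closed $p$-group. It bounds a normal map $W_1$ over $B$ such that, whenever $\delta(t)>0$, the bad components of $W_1^t$ bound over $B^t$.
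\end{proposition}

\begin{proof}
Let $e_p\in A(G)_{(p)}$ be the Dress idempotent with mark $1$ exactly at the $p$-subgroups. Then $|G|_{p'}e_p\in A(G)$. Choose multiples $c_p$ of $|G|_{p'}$ with $\sum c_p=1$, so that $c_p\equiv1$ mod $p$. Represent $\sum c_pe_p$ by a signed $G$-set $\Omega$ with prime power isotropy, and map it to $B_0$. The manifold $M_0=S(\xi|_\Omega)$ has the required degrees and bounds $D(\xi|_\Omega)$.

Let $\delta(t)>0$. For $L\leq C_G(t)$, the marks of $\Omega$ at $L\la t\ra$ and $LK_t$ agree. So $\Omega^t\smallsetminus\Omega^{K_t}$ is zero in $A(C_G(t))$, and it bounds an equivariant family of arcs $J\to B_0^t$. The bad components of $M_0^t$ bound $S(\xi^t|_J)$, and Lemma \ref{lem:bad} gives $M_1$. Let $W_1$ be the union of $D(\xi|_\Omega)$ and the bordism. The bad part of $W_1^t$ is $\bd D(\xi^t|_J)$.
\end{proof}

\section{Local surgery}\label{s:local}

Let $\pi$ be the set of primes dividing $2|G|$. Put $R_1=\bZ_{(\pi)}$, and $R_P=\bZ_{(p)}$ for a $p$-group $P\neq1$. We consider normal maps $A$ with closed isotropy, of two kinds.
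\begin{enumerate}[(a)]
\item $A\to X$ is closed of dimension $n-1$, with degrees as in Proposition \ref{pro:start}. Put $\bar A=A$.
\item $A\to X\times B$ has boundary $M\times M$, where $M$ is a solved map of kind (a). Put $\bar A=A\cup(\mathrm{cone}(M)\times M)$.
\end{enumerate}
Here $A$ is \emph{solved at $P$} if $\bar A^P$ is an $R_P$-homology sphere, and \emph{solved} if this holds for all closed $P$. In case (b), $\bar A^P$ is a closed $R_P$-homology manifold, and $\bar A$ maps to $X*X$ with unit degrees. Being solved at $P$ then means that $A^P\to X^P$ is an $R_P$-homology equivalence.

In both cases $\dim A^P=2k+1$ with $k$ odd. The group $\Gamma_P$ preserves the orientation, and acts freely outside a set of dimension at most $k$.

\begin{lemma}\label{lem:low}
Let $A$ be any normal map over a space $Z$, and let $R\subset\bQ$ be a subring. Let $A_P$ be the union of the components of $A^P$ with generic isotropy $P$, of dimension $d$, and put $m=\lfloor d/2\rfloor\geq2$. Suppose that the points of $A_P$ with larger isotropy form a set of dimension at most $m$. Suppose also that $Z^P$ is connected, with abelian fundamental group, and that $\pi_i(Z^P)\otimes R=0$ for $i<m$. Then interior surgeries with isotropy $P$ achieve that $\widetilde H_i(A_P;R)=0$ for $i<m$, and that $\pi_m(A_P)\otimes R\to H_m(A_P;R)$ is onto.
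\end{lemma}

\begin{proof}
By general position, spheres of dimension less than $d/2$ can be embedded in the generic stratum, disjointly from their translates. A null-homotopy in $Z^P$ trivializes the pullback of $\xi$ as a $P$-bundle, and so provides the framing for a surgery.

First make $A_P$ connected and kill the kernel on $\pi_1$. Then $\pi_1(A_P)$ is finite, of order invertible in $R$. Next kill $\pi_i\otimes R$ for $2\leq i<m$ in turn, using multiples that die in $Z^P$. Apply the Hurewicz theorem to the universal cover.
\end{proof}

We now define the obstruction in the middle dimension. Let $P$ be a closed $2$-group, possibly trivial. Let $g\neq1$ be an element of odd order in $\Gamma_P$ that is conjugate to its inverse. Choose a Sylow $2$-subgroup $Q$ of $\{y:ygy^{-1}=g^{\pm1}\}$, and put
$$Q_1=C_Q(g),\qquad H=\la g\ra Q,\qquad\sigma=\sum_{q\in Q_1}q.$$
Fix $y\in Q\smallsetminus Q_1$. Write $V^P$ in case (a), or $V^P\oplus V^P$ in case (b), as $V'\oplus V'$ for a complex $Q_1$-representation $V'$. Its real dimension is $k+1$. Let $\CC(-)$ denote cellular chains over $\bF=\overline{\bF}_2$, and let $\DD$ be the dual of the reduced chain complex of $S^{V'}$.

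For a character $\theta\neq1$ of $\la g\ra$ over $\bF$, with idempotent $e_\theta$, and a finite $H$-complex $Y$, set
$$h_j(Y)=H_j\bigl(\sigma(e_\theta\CC(Y)\otimes\DD)\bigr),\qquad s_\theta(Y)=\sum_{j<0}\dim h_j(Y)\bmod2.$$
The groups $h_j$ form a homology theory. The obstruction is
$$o_g(Y)=\sum_{\theta\neq1}s_\theta(Y)\,\theta(g)\in\bF.$$

The Brauer quotient of $e_\theta\CC(Y)\otimes\DD$ at $L\leq Q_1$ has the homology $e_\theta H_*(Y^L;\bF)$, shifted down by $\dim(V')^L$. We use the following known fact (see Bouc \cite{bouc}).

\begin{lemma}\label{lem:brauer}
If all Brauer quotients of a finite complex of permutation $\bF Q_1$-modules are exact below (or above) some degree, then the complex is homotopy equivalent to one that vanishes there.
\end{lemma}

\begin{proof}
A map that is onto on all Brauer quotients is onto on all fixed points, by induction, and hence splits. Cancel the bottom term and repeat. The other case is dual.
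\end{proof}

In particular, $e_\theta\CC(Y)$ is contractible if $g$ acts trivially on $H_*(Y^L;\bF)$ for all $L\leq Q_1$. We then call $Y$ \emph{negligible}. The invariant $s_\theta$ is additive under gluing along negligible subspaces. In particular $s_\theta(\bar A^P)=s_\theta(A^P)$.

The next proposition is modelled on local surgery for free actions \cite{pardon}. That half-dimensional fixed sets reduce the obstruction is an idea found in Morimoto \cite{morimoto}.

\begin{proposition}\label{pro:middle}
Let $P$ be closed, and let $A$ be solved at all closed $P'>P$. Suppose that Lemma \textup{\ref{lem:low}} has been applied to $A^P$ with $R=R_P$. If $P$ is a $2$-group, possibly trivial, suppose that $o_g(A^P)=0$ for each $g$ as above that is not inverted by an involution with $k$-dimensional fixed set in $A^P$. Then $A$ can be solved at $P$ by surgeries with isotropy $P$.
\end{proposition}

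\begin{proof}
Write $\Gamma=\Gamma_P$ and $\Lambda=R_P\Gamma$. Homology has coefficients in $R_P$.

\emph{Step 1: reduction to algebra.} The group $H_k(\bar A^P)$ is the kernel of $H_k(A^P)\to H_k(X^P)$. So we can choose $r$ free orbits $U$ of embedded copies of $S^k\times D^{k+1}$ in $A^P$, framed for surgery, whose cores generate it. Put $L=H_{k+1}(\bar A^P,U)$. There is an exact sequence
$$0\to H_{k+1}(\bar A^P)\to L\xrightarrow{\ \alpha\ }\Lambda^r\to H_k(\bar A^P)\to0.$$
Let $p$ be a prime that is not invertible in $R_P$. The map from $\bar A^P$ to $X^P$ or $(X*X)^P$ is a $p$-local homology equivalence on the singular set of every $p$-subgroup of $\Gamma$. The target is $p$-locally equivalent, on all fixed sets of $p$-groups, to a finite-dimensional complex. So the mapping cone has trivial Tate cohomology, and so does $L$. As $L$ is torsion free, it is projective. By duality $L\otimes\bQ\cong(\bQ\Gamma)^r$, and hence $L\cong\Lambda^r$.

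By Lefschetz duality, the boundary map $(\alpha,\beta)$ embeds $L$ as a self-annihilating summand of $H_k(\bd U)=\Lambda^r\oplus\Lambda^r$. The two coordinates count longitudes and meridians. Thus $\mu(x,x')=\alpha x\cdot\beta x'$ is a symmetric $\Gamma$-invariant form on $L$. Surgery on $U$ replaces $H_k$ by $\coker\beta$. A regular homotopy of $U$ in the free part replaces $\beta$ by $\beta+e\alpha$, for any integral matrix $e=u+u^*$ \cite[\S6]{wall}.

It is therefore enough to make $\beta+e\alpha$ invertible modulo the radical of $\Lambda$. The factors of the semisimple quotient that are stable under the involution can be treated separately. For a simple $\overline{\bF}_p\Gamma$-module $S$, let $E_S$ be the image of $\alpha$ on the corresponding multiplicity space. Then
$$\dim E_S=r\dim S-b_S,\qquad b_S=\dim\Hom_\Gamma(H_k(\bar A^P),S).$$
We need $\mu+e$ to be non-singular as a pairing of $E_S$ with $E_{S^*}$. These spaces have equal dimension because $L$ is free. So this can be arranged, unless $S$ is self-dual, $\dim E_S$ is odd, and $\mu$ and all the $e$ are alternating on $E_S$. For odd $p$ this exception requires $S$ to be symplectic. We rule out the exception in the remaining steps.

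Extend scalars to the Witt vectors $\cO$ of $\overline{\bF}_p$. Split $\alpha$ as the sum of an isomorphism and a map $\Pi\to\Pi'$ into the radical, where $\Pi\cong\Pi'$ is projective. The surjection $H_k(\bd U)\to L^*$, the symmetry of $\mu$ and Nakayama's lemma show that $\beta^*\colon\Pi'\to\Pi^*$ is an isomorphism. Hence
$$H_k(\bar A^P)\otimes\cO=\coker(\mu\colon\Pi\to\Pi^*),$$
and $b_S$ is the multiplicity in $\Pi$ of the projective cover of $S$. Let $\Phi$ be the character of $\Pi$. It is self-dual.

\emph{Step 2: odd $p$.} An ordinary irreducible character of symplectic type has even multiplicity in a rational representation, and also in a representation with a non-singular symmetric invariant form. So it has even multiplicity in $\Phi$. By Quillen \cite[Appendix]{quillen}, the Brauer lift of a symplectic $S$ is an integral combination of such characters and of characters $\eta+\bar\eta$. Its inner product with $\Phi$ is $b_S$, which is therefore even. So is $\dim S$.

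\emph{Step 3: $p=2$, adding spheres.} The trivial module is dealt with by adding a trivial sphere to $U$ if necessary, which we do last. Any other self-dual $S$ has an invariant symplectic form (Fong's lemma), so $\dim S$ is even.

Let $t\in\Gamma$ be an involution with $k$-dimensional fixed set. Near a generic fixed point the action looks like $\bR^k\times\bR^{k+1}$, where the isotropy group $K\ni t$ acts freely on $S^k\subset\bR^{k+1}$. Perturb $S^k$ to the graph of a small generic normal field $f\colon S^k\to\bR^{k+1}$. Its linking number with its $t$-translate is, up to sign, the degree of $v\mapsto f(v)-f(-v)$. This is odd by Borsuk's theorem. Since $t$ is the only involution in $K$, adding this sphere to $U$ adds to $\mu$ a summand $t+u+u^*+c$ modulo $2$, with $c$ a scalar. Add one such sphere for every such $t$.

Now $\mu$ is not alternating on $E_S$, unless every such $t$ acts on $S$ as an element of the form $u+u^*$. Assume that it does. As in Proposition \ref{pro:lee}(i), $\tr(g\mid S)=0$ for every $g$ inverted by such a $t$. It remains to show that $b_S$ is even.

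\emph{Step 4: the parity of $b_S$.} Let $\varphi$ be the Brauer character of $S$. Then $b_S=\sum\Phi(g)\varphi(g^{-1})/|C_\Gamma(g)|$, summed over the classes of odd order. If $Q_1$ is a Sylow $2$-subgroup of $C_\Gamma(g)$, then
$$\Phi(g)/|Q_1|\equiv\sum_\theta m_\theta\,\theta(g),\qquad m_\theta=\dim\sigma e_\theta(\Pi\otimes\bF),$$
and in particular each term is integral. Non-real classes cancel in pairs modulo $2$. The identity and the classes of Step 3 contribute $0$. For any other $g$, the number $m_1$ is even because $\Pi$ is free over $Q$. So it suffices to show that $m_\theta\equiv s_\theta(\bar A^P)$ for $\theta\neq1$.

The $Q_1$-singular set of $\bar A^P$ is negligible, so $e_\theta\CC(\bar A^P)$ is equivalent to a $Q_1$-free complex. Hence $h_j=0$ for $j<-1$, and $h_{-1}$ is the module of $Q_1$-coinvariants of $e_\theta H_k(\bar A^P;\bF)$. Thus $m_\theta-\dim h_{-1}$ is the rank of the form $\mu(\sigma x,yx')$ on $e_\theta(\Pi\otimes\bF)$. We show that this form is alternating. We have
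$$\mu(\sigma x,yx)=\sum_{q\in Q\smallsetminus Q_1}\mu(x,qx),$$
and the terms for $q\neq q^{-1}$ cancel in pairs. If $q$ is an involution and $x\in L$, then $\mu(x,qx)$ is, modulo $2$, half the number of points in $x\cap qx\subset\bd U$. Indeed, the latter is a quadratic function refining $x\cdot qx'$ \cite{bl}, and it vanishes on longitudes and on meridians. The cycle $x$ bounds a chain $c$ in the closure of $A^P\smallsetminus U$. A generic $c$ misses the fixed set of $q$, whose dimension is less than $k$. So the $1$-manifold $(c\cap qc)/q$ shows that this number is even.
\end{proof}

\section{Vanishing of the local obstructions}\label{s:vanish}

This section proves the local existence theorem.

\begin{theorem}\label{thm:local}
For a suitable $l$, there is a solved normal map $M$ of kind \textup{(a)}, and a solved normal map $N$ of kind \textup{(b)} with $\bd N=M\times M$.
\end{theorem}

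By Proposition \ref{pro:V}(iii), two types of element $g\in\Gamma_P$ have to be considered. Either no involution inverts $g$, or $P=1$ and $g$ is critical.

For the first type, the character of $V^P$ vanishes on $Q\smallsetminus Q_1$, so $V^P$ is induced from a representation of $Q_1$. Tensor that representation with a faithful character of $\la g\ra$ and induce it to $H$. This gives an $H$-representation $V_g$ that restricts to $V^P$ on $Q$, and on whose unit sphere $\la g\ra$ acts freely.

\begin{lemma}\label{lem:weak}
Suppose that no involution inverts $g$. Let $T$ be an $H$-normal map over $B^P$ of dimension $n(P)$, or the product of one with $D(V_g)$, or an $H$-normal map over $(B\times B)^P$ of dimension $2n(P)$. Then $s_\theta(\bd T)=0$ for all $\theta\neq1$.
\end{lemma}

\begin{proof}
For a tame involution $t\in Q_1$, the group $K_t\cap H$ is normalized by $g$, so it lies in $Q_1$. By Proposition \ref{pro:V}(ii), the generic isotropy groups on $T^L$, for $L\leq Q_1$, therefore lie in $Q_1$. Apply Lemma \ref{lem:low} with $R=\bZ_{(2)}$ to each $T_L$ of positive dimension, in decreasing order of $L\leq Q_1$. Afterwards $g$ preserves every component of positive dimension in every $T^L$. Hence $e_\theta H_i(T^L)=0$ below the middle dimension, and $e_\theta H_i(T^L,\bd T^L)=0$ above it.

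By Lemma \ref{lem:brauer}, up to homotopy, $e_\theta\CC(T)\otimes\DD$ lies in degrees $\geq0$ and $e_\theta\CC(T,\bd T)\otimes\DD$ lies in degrees $\leq0$. So multiplication by $\sigma$ maps $e_\theta H_{k+1}(T)$ onto $h_0(T)$, and $h_0(T,\bd T)$ injects into $e_\theta H_{k+1}(T,\bd T)$. Let $I$ be the image of $H_{k+1}(T;\bF)$ in $H_{k+1}(T,\bd T;\bF)$. The exact sequence of the pair gives
$$s_\theta(\bd T)\equiv\dim\sigma e_\theta I+\sum_j\dim h_j(T,\bd T).$$
The form $(\sigma x,\sigma x')\mapsto\sigma x\cdot yx'$ on $\sigma e_\theta I$ is non-singular. It is alternating because $Q\smallsetminus Q_1$ contains no involution. So the first term is even.

Modulo $2$, the second term is an Euler characteristic. Since $V'$ is complex, $\DD$ has Euler characteristic $1\in A(Q_1)$. An orbit of cells $H/L$ therefore contributes $\dim\sigma e_\theta\bF[H/L]$. This vanishes unless $L\cap Q_1=1$. In that case $L\leq\la g\ra$, and the dimension is $0$ or $2$.
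\end{proof}

Now let $g$ be critical, inverted by $t$. Then $Q_1=1$, and $h_*$ is a shift of $e_\theta H_*$. For a closed manifold $A$ as in Proposition \ref{pro:lee}(ii), we have $s_\theta=s_{\bar\theta}$, and so
\begin{equation}\label{eq:crit}
o_g(A)=s_g(A)+\sch(A)=\sch(A^g)+\sch(A).
\end{equation}
This depends only on $\la g\ra$. It vanishes if $A$ bounds a normal map $T$ over $X$ or $X\times B$. Indeed, $\chi(T^g)$ is even since $t$ acts freely on $T^g$, and $\chi(T)$ is even since a four-subgroup has no fixed points. By additivity, $o_g$ is a bordism invariant for maps of both kinds.

For a critical subgroup $C$, let $Q_C\ni t$ be a Sylow $2$-subgroup of $N_G(C)$. It is cyclic and acts faithfully on $C$. The next result supplies manifolds that correct $o_g$.

\begin{proposition}\label{pro:corr}
For a suitable $l$ and each critical $C$, there are closed normal maps $Y_C$ over $X$ and $Y_C'$ over $X\times B$, of dimensions $n-1$ and $2n-1$, with these properties.
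\begin{enumerate}[\upshape(i)]
\item For critical $g$, both $o_g(Y_C)$ and $o_g(Y'_C)$ equal $1$ if $\la g\ra$ is conjugate to $C$, and $0$ otherwise.
\item If $M$ is bordant over $X$ to the union of $M_1$ and some of the $Y_{C'}$, then $M\times Y_C$ bounds a normal map $N_C$ over $X\times B$.
\item $Y_C$, $Y_C'$ and $N_C$ have the form $G\times_{CQ_C}(\eps_C\times A)$, where $A$ has isotropy in $C$. These descriptions are compatible along $\bd N_C$.
\item $Y_C$ bounds an unoriented $G$-manifold in which involutions have fixed sets of dimension less than $n/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $Q=Q_C$. By (W4), $\psi$ vanishes on the elements of $Q$ of order at least $4$. So $V_0|_Q$ is the sum of copies of $\bR Q$ and a representation $U$, of dimension $a>0$, with $Q$ acting freely on $S(U)$. The reduced $KO$-group of the lens space $S(U\oplus U)/Q$ is finite. Choose $l$ large and congruent to $1$ modulo its order, for all $C$ at once. Then $j=(n(C)-a)/|Q|$ is positive and even.

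\emph{The fixed set.} Let $t$ act on $\mathbb CP^j$ by conjugation, and put $\PP=\Map_{\la t\ra}(Q,\mathbb CP^j)$. Its Euler characteristic is odd. By general position, $T\mathbb CP^j$ has a complement of rank $j$ in a trivial complex bundle, compatible with conjugation.

The group $Q/\la t\ra$ permutes the non-trivial real irreducible representations of $C$ freely. For each orbit choose one of them, regarded as a complex line, and tensor it with a complex bundle with conjugation over $\PP$, whose rank is its multiplicity in $V$. For one orbit use the above complement plus a trivial bundle, as Proposition \ref{pro:V}(iv) allows. For the others use trivial bundles. Inducing the sum from $C\la t\ra$ gives a $CQ$-bundle $\nu$ over $\PP$. Its fibres are $V/V^C$ as $C$-representations, and $T\PP\oplus\nu\cong\frac{n-a}{|Q|}\bR Q$ as $Q$-bundles. Therefore
$$(U\oplus T\PP\oplus\nu)-V=(l-1)\bigl(\tfrac a{|Q|}\bR Q-U\bigr)$$
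as virtual $Q$-bundles, and this is zero over $S(U\oplus U)\times\PP$. Map $S(U\oplus U)$ into a $Q$-invariant fibre of $S(\xi)$. These data define a $Q$-map
\begin{equation}\label{eq:map}
S(U\oplus U)\times\PP\to\wh X^C\to\wh B^C,
\end{equation}
under which $\xi^C$ pulls back to $U\oplus T\PP$. We obtain free $Q$-normal maps
$$F=S(0\oplus U)\times\PP\to\wh X^C,\qquad F'=S(U\oplus U)\times\PP\times\PP\to\wh X^C\times\wh B^C.$$
Both have $\sch=1$.

\emph{Lifting.} Localize all bordism groups at $2$. Let $\Omega^{\rm free}_*$ denote bordism of free $Q$-normal maps, and let $Z$ be $X$ or $X\times B$. The groups $\Omega_*^{\rm free}(\wh Z^C,Z^C)$ are rational vector spaces, because $Z^C\to\wh Z^C$ is a mod $2$ equivalence. The space $\wh Z^C$ has no odd rational homology below degree $n-1$. The space $Z^C$ is a rational $(n(C)-1)$-sphere, and $2n(C)<n$. Two things follow. First, $F$ and $F'$ are torsion classes, so they lift to $Z^C$. Second,
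\begin{equation}\label{eq:inj}
\Omega^{\rm free}_{2n(C)-2}(Z^C)\to\Omega^{\rm free}_{2n(C)-2}(\wh Z^C)\quad\text{is injective.}
\end{equation}

Let $\Omega_*(Z)$ denote bordism of $CQ$-normal maps with isotropy in $C$, where now $Z$ may also be $B$. Taking $C$-fixed sets maps it to $\Omega_*^{\rm free}(Z^C)$. In the Conner--Floyd exact sequence of this map, $e_C$ is the identity on $\Omega_*^{\rm free}(Z^C)$. It is zero on the remaining terms, by Lemma \ref{lem:nil}. Hence
\begin{equation}\label{eq:iso}
e_C\,\Omega_*(Z)\cong\Omega_*^{\rm free}(Z^C),
\end{equation}
with a shift of degree. So there are manifolds $A$ and $A'$ whose classes correspond to odd multiples of the lifts of $F$ and $F'$. Since $B^C$ is rationally acyclic, we may assume, after a further odd multiple, that the integral class of $A$ over $B$ has $2$-power order. Define $Y_C$ and $Y_C'$ from $A$ and $A'$ by the formula in (iii). Part (i) follows from \eqref{eq:crit}, the marks of $\eps_C$, and the fact that $[N_G(C):CQ]$ is odd.

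\emph{The product.} For (ii) and (iii), we show that $M\times A$ bounds over $X\times B$. Its class has $2$-power order and is fixed by $e_C$. By \eqref{eq:iso} and \eqref{eq:inj}, it suffices to show that $M^C\times F$ bounds over $\wh X^C\times\wh B^C$.

Over $\wh X^C$, the manifold $M^C$ is bordant to a manifold $F_1$ that has a $Q$-map $\phi$ to $S(U)$. Indeed, $M_0^C$ maps to the free $Q$-set $\Omega^C$. The manifold $(Y_{C'})^C$ bounds unless $C'$ is conjugate to $C$, by the marks of $\eps_{C'}$. Finally, $(Y_C)^C$ is bordant to copies of $N_G(C)\times_{CQ}F$, which maps to a free $Q$-complex of dimension $a-1$ and hence to $S(U)$. Now compose the map
$$F_1\times D(U)\to S(U\oplus U),\qquad(x,v)\mapsto\bigl(\sqrt{1-|v|^2}\,\phi(x),v\bigr),$$
with \eqref{eq:map}. This makes $F_1\times D(U)\times\PP$ the required null-bordism.

For (iv), note that $A$ and $S(U)\times\bR P(\nu\oplus\bR)$ have the same $C$-fixed data up to unoriented bordism. As above, they become bordant after multiplication by $\eps_C$, with isotropy in $C$. The second manifold bounds $D(U)\times\bR P(\nu\oplus\bR)$, in which $t$ fixes a set of dimension at most $(n-a)/2$.
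\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $Y$ be the union of the $Y_C$ over the conjugacy classes of critical $C=\la g\ra$ with $o_g(M_1)\neq0$. Then $M_1\sqcup Y$ is of kind (a), because the marks of $\eps_C$ are divisible by $|C|$ and vanish at $1$. Let $M$ be any map of kind (a) bordant to it. Then $o_g(M)=0$ for all critical $g$. Adding the bordism to $W_1$ gives a normal map $W_0$ over $B$ with $\bd W_0=M\sqcup-Y$.

Suppose that no involution inverts $g\in\Gamma_P$. We claim that $M^P$ bounds an $H$-normal map $W$ over $B^P$. If $P\neq1$, take $W=W_0^P$. If $P=1$, then $H$ contains no critical element, because $Q_1\neq1$. So $H$ meets each conjugate of $CQ_C$ in a $2$-group, on which $\eps_C$ vanishes. Hence $Y=Y_+\sqcup-Y_+$ as an $H$-normal map, and we take $W=W_0\cup(Y_+\times I)$. Lemma \ref{lem:weak} now gives $o_g(M^P)=0$.

Apply Lemma \ref{lem:low} and Proposition \ref{pro:middle} to $M_1\sqcup Y$, taking the closed subgroups in decreasing order. This yields a solved $M$. The surgeries create no bad components, so $W_0$ has the same ones as $W_1$.

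Let $N_Y$ be the union of the corresponding $N_C$, and put $N_0=(M\times W_0)\cup N_Y$. Its boundary is $M\times M$. The bad components of $N_0^t$ are products of $M^t$ with manifolds that bound, so Lemma \ref{lem:bad} removes them.

Let $g$ be critical. Cap off $W_0$ using Proposition \ref{pro:corr}(iv), and let $W'$ be the component with boundary $M$. Formula \eqref{eq:crit} applies to the closed manifold $N_0\cup(M\times W')$. By the K\"unneth formula, $s_\theta(M\times W')$ is the Euler characteristic of $e_\theta H_*(W')$, which depends only on $\ker\theta$. So $o_g(N_0)$ lies in $\bF_2$ and depends only on $\la g\ra$. We make all these invariants zero by adding some of the $Y_C'$.

Finally, suppose again that no involution inverts $g\in\Gamma_P$, and let $N$ be any map in the resulting bordism class. Then $N^P\cup-(M^P\times W)$ bounds an $H$-normal map over $(B\times B)^P$. For $P\neq1$ it is bordant to a double. The same holds for $P=1$, since $N_Y$ and the $Y_C'$ split over $H$ just as $Y$ does. By Lemma \ref{lem:weak}, $s_\theta(N^P)=s_\theta(M^P\times W)$.

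The spaces $M^P$ and $S(V_g)$ are negligible. The maps $M^P\to X^P\leftarrow S(V^P)$ are mod $2$ equivalences on the fixed sets of all subgroups of $Q_1$. So $\CC(M^P)$ and $\CC(S(V_g))$ are homotopy equivalent over $\la g\ra\times Q_1$. Since $D(V_g)\times M^P$ and its boundary are negligible, Lemma \ref{lem:weak} gives
$$s_\theta(M^P\times W)=s_\theta(S(V_g)\times W)=s_\theta\bigl(\bd(D(V_g)\times W)\bigr)=0.$$
Thus all obstructions vanish, and the same induction produces a solved $N$.
\end{proof}

\section{From homology spheres to homotopy spheres}\label{s:int}

For free actions, the surgery obstruction can be removed by doubling the period \cite{mtw}. In this section we prepare a geometric form of that idea.

Let $\bZ'=\bZ[1/2|G|]$, and let $\mathcal G$ be the Grothendieck group of finite $\bZ'G$-modules. Write $\fb^\vee$ for the dual of $\fb\in\mathcal G$, and $\bd\colon K_1(\bQ G)\to\mathcal G$ for the boundary map. For a finite $G$-complex or pair $A$, put
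$$\fa(A)=\sum(-1)^i[\operatorname{tors}H_i(A;\bZ')]\in\mathcal G.$$
This is additive in any long exact sequence whose torsion free quotients form an exact sequence.

Let $\cI\leq\mathcal G$ be generated by the elements $\bd(a)$, where $P$ is closed and $a\in\bZ\Gamma_P$ is invertible over $\bZ_{(\pi)}$ and acts on $\bQ[G/P]$. Already the elements with $P=1$ generate a subgroup of finite index, because $\widetilde K_0(\bZ G)$ is finite. The main result of the section is the following.

\begin{proposition}\label{pro:int}
Let $\Sigma$ be a closed, simply connected normal map over $B\times B$ of dimension $2n-1$, with closed isotropy. Suppose that $\Sigma$ is a $\bZ_{(\pi)}$-homology sphere and that every closed subgroup has fixed points. If $\fa(\Sigma)=\fb+\fb^\vee$ with $\fb\in\cI$, then surgeries with closed isotropy turn $\Sigma$ into a homotopy sphere.
\end{proposition}

The first lemma will be used to verify the hypothesis.

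\begin{lemma}\label{lem:compare}
Let $A$ and $A'$ be finite $G$-complexes with closed isotropy, all of whose fixed sets have Euler characteristic zero. Suppose that they are joined by a chain of $G$-maps that are isomorphisms on integral homology modulo torsion. Suppose also that, for each $p\in\pi$, these maps are $\bZ_{(p)}$-homology equivalences on the fixed sets of all $p$-subgroups. Then $\fa(A)-\fa(A')\in\cI$.
\end{lemma}

\begin{proof}
In each complex, identify the $G$-sets of even and odd cells. The chain of maps determines a rational chain equivalence up to homotopy. It has a torsion $\tau\in K_1(\bQ G)$, with $\bd\tau=\pm(\fa(A)-\fa(A'))$.

For $p\in\pi$, both complexes give finite projective complexes over the $\wh\bZ_p$-linear orbit category of closed $p$-subgroups. Here a cell with isotropy of order prime to $p$ gives a projective module supported at $G/1$. The two complexes are chain equivalent, so the image of $\tau$ in $K_1(\wh\bQ_pG)$ comes from $K_1$ of that category. The category ring is triangular, so this image is a product of units of the rings $\wh\bZ_p\Gamma_P$.

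For each $P\neq1$, approximate the corresponding unit by an element $a_P\in\bZ\Gamma_P$ that is close to $1$ at the other primes of $\pi$. The image of $K_1(\wh\bZ_pG)$ is open, so it contains $\tau\prod a_P^{-1}$ for every $p\in\pi$. By the localization sequence, this element comes from a unit of the semilocal ring $\bZ_{(\pi)}G$. Hence $\bd\tau\in\cI$.
\end{proof}

A matrix over $\bZ G$ is \emph{even} if it has the form $u+u^*$.

\begin{lemma}\label{lem:arith}
Let $\lambda$ be a non-singular, symmetric, $G$-invariant linking form on a finite module $\Theta$. Suppose that $[\Theta]=2[\bZ G/c]$ in $\mathcal G$, where the integer $c$ is prime to $\pi$. Then $(\Theta,\lambda)\cong(\coker\beta,\beta^{-1})$ for some even matrix $\beta$.
\end{lemma}

\begin{proof}
Let $\beta_0$ be the orthogonal sum of $\left(\begin{smallmatrix}0&c\\c&0\end{smallmatrix}\right)$ and $r-1$ hyperbolic planes, with $r$ large. A prime $q\mid c$ is odd, and $\wh\bZ_qG$ is a product of matrix rings over unramified valuation rings. By Morita equivalence and Jordan splitting, the $q$-part of $\lambda$ is presented by a hermitian $2r\times2r$ matrix $\beta_q$ that has a unimodular summand in each factor. Its reduced norm, or its Pfaffian in a factor of symplectic type, has the same valuation as that of $\beta_0$. We make them equal by changing the unimodular summand. For all other primes put $\beta_q=\beta_0$.

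Let $SL=SL_{2r}(\bQ G)$, viewed as an algebraic group over $\bQ$. Then $\beta_q$ is a $\wh\bQ_q$-point of $SL/SU(\beta_0)$, and its orbit is a class in $H^1(\wh\bQ_q,SU(\beta_0))$. We claim that these classes come from a single rational point $\beta$.

In the factors of unitary or symplectic type, the group is simply connected and the local sets $H^1$ are trivial \cite[Theorem 6.4]{pr}. A factor of orthogonal type has a totally real centre $K$, and is split at the real places. The spin covering gives a map $H^1(-,SO)\to H^2(-,\{\pm1\})$. It is onto over $K$ and bijective over the non-archimedean completions \cite[\S6.5]{pr}. Since $K$ has a real place, any finite set of non-archimedean invariants occurs for an element of order at most two in its Brauer group. This gives a global class. Its image in $H^1(K,SL)$ is trivial because the reduced norm is onto. The claim follows.

By strong approximation for $SL$ \cite[Theorem 7.12]{pr}, we can move $\beta$ in its rational orbit so that it is equivalent to $\beta_q$ over $\wh\bZ_qG$ for every $q$. Then $\beta$ is integral and even, and it presents $\lambda$.
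\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:int}]
Let $T$ be a $\bZ_{(\pi)}$-homology cobordism from $\Sigma$ to $\Sigma'$. Duality gives
$$\fa(\Sigma')=\fa(\Sigma)+\fa(T,\Sigma)+\fa(T,\Sigma)^\vee.$$
Given a generator $\bd(a)$ of $\cI$, attach a trivial handle with isotropy $P$ and index $i=2$ or $3$. Then attach one of index $i+1$ with incidence $a$. This realizes $\fa(T,\Sigma)=\pm\bd(a)$ with either sign. So we may assume that $\fa(\Sigma)=0$.

Put $k=n-1$. Suppose that $\Sigma$ is $(i-1)$-connected with $2\leq i<k$, and let $a=|H_i(\Sigma;\bZ)|$. Attach free $(i+1)$-handles along generators of $H_i$. The trace is $i$-connected. By the Hurewicz theorem, $a$ times the class of each handle is represented by a sphere in the new boundary. Attach free $(i+2)$-handles along these spheres. Framings exist because $B\times B$ is contractible. The result is an $i$-connected $\bZ_{(\pi)}$-homology sphere, and $\fa$ has changed by an even multiple of $[\bZ G/a]$.

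We thus reach a $(k-1)$-connected $\Sigma$ whose linking form on $\Theta=H_k(\Sigma;\bZ)$ satisfies the hypothesis of Lemma \ref{lem:arith}. Let $\beta$ be the resulting matrix. Represent the standard generators $x_i$ of $\coker\beta$ by free orbits of framed spheres. Take each sphere to be the band sum of two parallel copies of a sphere representing $x_i/2$. The rational linking matrix is then divisible by $4$ over $\bZ_{(2)}G$, and it is congruent to $\beta^{-1}$ modulo $\bZ G$. So the difference is an even matrix. After a regular homotopy, the linking matrix equals $\beta^{-1}$.

The $k$-th homology of the exterior of the link is an extension of $\Theta$ by the free module on the meridians. Linking numbers identify it with $\beta^{-1}(\bZ G)^{2r}$, and this module is generated by the longitudes. Surgery on the link therefore gives a $k$-connected manifold, which is a homotopy sphere.
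\end{proof}

\section{Proof of main theorems}\label{s:main}

\begin{proof}[Proof of Theorem B]
Apply Theorem \ref{thm:local} once, and denote the resulting data by $\xi_*$, $X_*$ and $M_*$. Apply it again with $\xi_0$ replaced by $[\mathcal G:\cI]$ copies of $\xi_*$. This gives $M$ and $N$ for a bundle $\xi=\xi_*^{\oplus m}$, where $m\mathcal G\leq\cI$. Lemma \ref{lem:compare} applies to the chain
$$N\to X\leftarrow S(\xi)\to S(\xi_*)^{*m}\to X_*^{*m}\leftarrow M_*^{*m},$$
in which the exponent denotes an $m$-fold join. The derived tensor product of two finite $\bZ'G$-modules has Euler characteristic zero in $\mathcal G$. So the K\"unneth formula gives $\fa(M_*^{*m})=m\fa(M_*)$ and $\fa(M\times M)=0$. Hence $\fa(N)\in\cI$, and duality gives $\fa(N)^\vee=\fa(N,\bd N)=\fa(N)$.

Glue two copies of $N$ by interchanging the factors of $M\times M$. Since $\dim M$ is odd, the result $\Sigma$ is a closed normal map over $B\times B$. It is simply connected, because $N$ is by the proof of Lemma \ref{lem:low}. By the Mayer--Vietoris sequence it is a $\bZ_{(\pi)}$-homology sphere. Since $M\to X$ has degree one, the torsion free parts of that sequence are exact. So $\fa(\Sigma)=2\fa(N)=\fa(N)+\fa(N)^\vee$. Proposition \ref{pro:int} gives a homotopy sphere of dimension $2n-1$ with closed isotropy, in which $t$ fixes a set of dimension $2\delta(t)n-1$.
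\end{proof}

Before proving Theorem A, we examine the simple groups.

\begin{lemma}\label{lem:simple}
Let $L$ be a simple group of $2$-rank two. Suppose that all its involutions are tame, and that none inverts an element of order $pq$ with $p\neq q$ odd primes. Then $L$ is $A_5$, $A_6$, $PSL_2(7)$, $PSL_2(17)$, $PSU_3(3)$ or $PSU_3(4)$.
\end{lemma}

\begin{proof}
By \cite{abg}, $L$ is $A_7$, $M_{11}$, $PSU_3(4)$, or one of $PSL_2(q)$, $PSL_3(q)$, $PSU_3(q)$ with $q$ odd. In $A_7$, $M_{11}$ and $PSL_3(q)$, an involution centralizes a dihedral group of order twice an odd prime. In $PSU_3(q)$ with $q\geq5$, the group $K_t^+$ contains $SU_2(q)$. These involutions are not tame.

Consider $PSL_2(q)$ with $q\equiv\epsilon$ mod $4$, where $\epsilon=\pm1$. The centralizer of an involution is dihedral of order $q-\epsilon$, so $q=2^i+\epsilon$. An involution inverts an element of order $2^{i-1}+\epsilon$, so this number is a prime power too. One of the two numbers is divisible by $3$, and hence equals $3$ or $9$. So $q\in\{5,7,9,17\}$.
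\end{proof}

\begin{proof}[Proof of Theorem A]
The conditions are necessary by Smith theory, \cite[Theorem A]{hy} and Theorem \ref{thm:nec}. For the converse, suppose that $G$ has a weight function $\delta$, but none that satisfies (W4). We show that $\bar G=G/O(G)$ is $PSL_2(17)$.

By Lemma \ref{lem:char}(i), $Z(G_2)$ is cyclic and (W4) fails at its involution $z$. So $0<\delta<\frac12$ everywhere, and all involutions are tame and not rigid. If $z$ were conjugate to no other involution of $G_2$, then the values $\frac12$ on its class and $\frac14$ elsewhere would satisfy (W1)--(W4). Hence $z$ lies in a four-group whose involutions are all conjugate.

We claim that $z$ centralizes $O(G)$. Let $P$ be a $G_2$-invariant Sylow $p$-subgroup of $O(G)$. By the Frattini argument, the three involutions are conjugate in $N_G(P)$. The group $P$ has a characteristic subgroup of exponent $p$ on which its $p'$-automorphisms act faithfully \cite[Theorem 5.3.13]{gor}. This subgroup has rank at most two, so it has at most two generators. If $z$ acted non-trivially, we would obtain a four-group in $GL_2(p)$ whose involutions are all conjugate. That is impossible, since one of them is $-1$. The claim follows.

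Thus $\bar G$ contains a Frobenius group $\la g\ra\rtimes\la x\ra$ of order $4p$, with $x\in K_z^+$ and $p\equiv1$ mod $4$. Involutions and their centralizers lift to $G$, so the involutions of $\bar G$ satisfy the hypotheses of Lemma \ref{lem:simple}. Every minimal normal subgroup of $\bar G$ contains $z$, and hence $g$. So there is only one, it is a simple group $L$ from that lemma, and $\bar G\leq\operatorname{Aut}(L)$.

The prime $p$ excludes $PSL_2(7)$ and $PSU_3(3)$. For the other four groups, every non-inner automorphism of order two centralizes a dihedral group of order $6$ or $10$. So all involutions of $\bar G$ lie in $L$, and $x\in L$. The groups $A_5$ and $A_6$ contain no Frobenius group of order $20$, and in $PSU_3(4)$ the group $K_z^+$ is a four-group. Hence $\bar G=L=PSL_2(17)$.
\end{proof}

\begin{proof}[Proof of Corollary C]
Each group in the list of \cite{abg} has a single class of involutions. So a weight function must be constant with value $\frac13$, and Lemma \ref{lem:simple} applies. Conversely, in the five listed groups $K_t$ is $\bZ/2$, $\bZ/4$, $\bZ/4$, $Q_8$ and $\bZ/2$ respectively, and no involution is rigid. They are $\Qd(p)$-free of rank two (see \cite[Theorem C]{hy2}), so Theorem A applies.
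\end{proof}

\begin{proof}[Proof of Corollary D]
We follow the method of \cite{adu,uy}. Let $\Sigma^m$ be the homotopy sphere constructed above, so $m$ is odd. For each isotropy group $P\neq1$, induce the reduced regular representation from its subgroup of prime order. Suitable multiples form a compatible family. By \cite[Theorem 2.7]{lo}, there is a complex $G$-bundle $\eta$ over $\Sigma$ such that $G$ acts freely on $S(\eta)$.

After passing to a large multiple, $\eta$ is non-equivariantly trivial, since $\pi_m(BU)=0$. So $S(\eta)\cong\Sigma\times S^j$ with $j>m$. A homotopy sphere is stably parallelizable, so $\Sigma\times D^{j+1}\cong S^m\times D^{j+1}$ by the $h$-cobordism theorem. Hence $S(\eta)\cong S^m\times S^j$.

If $G$ has no four-subgroup, Theorem B applies with $\delta\equiv\frac12$. If $G$ has a four-subgroup and a central involution $z$, put $\delta(z)=0$ and $\delta(t)=\frac12$ for $t\neq z$. Every four-subgroup contains $z$, and $K_t^+=\la t,z\ra$ for $t\neq z$. So (W1)--(W4) hold.
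\end{proof}

\end{document}
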